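# Daughter singularities obstruct the zero surface tension limit of Hele-Shaw flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Siegel and Tanveer predicted in 1996 that arbitrarily small surface tension can singularly perturb an expanding Hele-Shaw bubble in order-one time, while the solution without surface tension is still smooth. We prove this. For every analytic initial curve, the zero surface tension limit holds for a positive time. It fails on every time interval extending past the impact time $t_d$ of a nondegenerate daughter singularity. In general the failure occurs in some $C^k$ norm. Under explicit geometric conditions it occurs in $C^1$, or even in $C^0$ among interfaces of bounded slope. The results apply to every noncircular expanding ellipse and to the classical three-fold bubble.

## 1. Introduction

Let $\Gamma(t)\subset\mathbb C$ be a counterclockwise Jordan curve. Write $\mathbf t$ for its unit tangent, $n=-i\mathbf t$ for its outward normal, $\kappa$ for its curvature (positive on circles) and $V$ for its normal velocity. The expanding bubble with surface tension $\tau\ge0$ obeys
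$$
\Delta\phi=0\ \text{ outside }\Gamma(t),\qquad \phi=\log|z|+O(1)\ \text{ at }\infty,\qquad \phi=\tau\kappa,\quad V=\partial_n\phi\ \text{ on }\Gamma(t). \tag{HS$_\tau$}
$$
The first three conditions define the *potential* $\phi$ of a curve. Solutions are classical, meaning $C^1$ in time with values in smooth curves. We fix an analytic initial curve $\Gamma_0$, independent of $\tau$, and let $\tau\to0$. The limit problem is ill-posed, but is solvable for analytic data.

### Previous results

Tanveer [14] found by formal asymptotics that surface tension creates a "daughter singularity" at each initial zero of the derivative of the conformal map. Siegel, Tanveer and Dai [12, 13] predicted that its impact on the interface destroys the limit. Computations of Ceniceros and Hou [2], and of Pauné, Siegel and Casademunt [10], support this.

The closest rigorous result is due to Costin and Tanveer [3]. They proved that complex singularities form in the modified Harry Dym equation, a local model for the birth of the daughter singularity. They describe this as a first step towards the prediction. Xie and Tanveer [15] proved a singular effect of surface tension on *steady* fingers.

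For the evolution problem, the zero surface tension limit was established by Ambrose [1] and by Flynn and Nguyen [5], in the *stable* regime. I know of no earlier proof of either nonconvergence or convergence for general analytic data in the unstable problem above.

### New results

Call a solution $\Gamma_t=\partial D_t$ of (HS$_0$) on $[0,T]$ *analytic* if its exterior conformal map $Z(w,t)=c(t)w+O(1)$, $c>0$, is univalent in $|w|>r_0$ for some $r_0<1$, and real analytic in $t$. Its speed $V_0=1/|Z_w|$ is positive, so the domains $D_t$ increase. Let $\kappa_0$ be its curvature, and $\dot V_0$ the derivative of $V_0$ along normal trajectories.

The Schwarz function $S(z,t)$ is holomorphic near $\Gamma_t$ and equals $\bar z$ on $\Gamma_t$. It continues to $D_T\setminus D_t$ (Section 2). Since $S(Z(w))=\overline{Z(1/\bar w)}$, the zeros of $S_z$ are the reflections of the zeros of $Z_w$. After this reflection, a daughter singularity is a fixed point of the plane, namely a zero of $S_z(\cdot,0)$. The following condition says that the first zero met by the interface is a nondegenerate initial one.

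**(H)** There are $t_d\in(0,T)$ and $z_0\in\Gamma_{t_d}$ such that:

- $S_z(\cdot,t)\ne0$ on $D_{t_d}\setminus D_t$ for $0\le t<t_d$;
- $S_z=0$ and $S_{zz}S_{zt}\neq0$ at $(z_0,0)$;
- $S_z(z_0,t)\ne0$ for $0<t\le t_d$.

**Theorem 1 (nonconvergence).** *Let $\Gamma_t$ be an analytic solution on $[0,T]$ satisfying (H). Let $\tau_j\downarrow0$. There is no sequence of solutions of (HS$_{\tau_j}$) on $[0,T]$, starting from $\Gamma_0$, that are normal graphs over $\Gamma_t$ with heights $h_j$ satisfying any one of the following, uniformly in $t$.*

*(a) $h_j\to0$ in $C^k$ for every $k$.*

*(b) $h_j\to0$ in $C^1$, where for all $t\in[0,T]$*
$$\dot V_0+2\kappa_0V_0^2>0\quad\text{on }\Gamma_t. \tag{1.1}$$

*(c) $h_j\to0$ in $C^0$ with bounded slopes, where for all $t\in[0,T]$*
$$\min_{\Gamma_t}\big(\dot V_0/V_0+3\kappa_0V_0\big)>\max_{\Gamma_t}\big(\kappa_0V_0+2|\partial_sV_0|\big). \tag{1.2}$$

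Here $T$ may be arbitrarily close to $t_d$. Every sequence is excluded, so the deviation has order one. For instance, under (1.1) there is $c>0$ such that, for all small $\tau>0$, no solution stays within $C^1$ distance $c$ of $\Gamma_t$ up to time $T$. Without (1.1), a diagonal argument gives the same conclusion in some fixed $C^k$.

Let $S_z^{-1/2}$ denote the branch equal to $\mathbf t$ on $\Gamma_t$.

**Theorem 2 (convergence).** *Let $\Gamma_t$ be an analytic solution on $[0,T]$. Let $\gamma$ be a smooth Jordan curve bounding a domain $O\supset\overline{D_T}$. Suppose that for each $t\in[0,T]$ the function $S(\cdot,t)$ continues to a neighbourhood of $\overline O\setminus D_t$, with $S_z\neq0$ there, and that*
$$\operatorname{Re}\big[(S_z^{-1/2}/\mathbf t_\gamma)^3\big]>0\quad\text{on }\gamma. \tag{1.3}$$
*Then for small $\tau$, (HS$_\tau$) has a solution on $[0,T]$ starting from $\Gamma_0$. Its conformal map is $Z+O(\tau)$ on a fixed neighbourhood of the unit circle. For every analytic Jordan curve $\Gamma_0$, these hypotheses hold for some $T>0$.*

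For $m\ge2$ and $0<b_0<1$, consider the classical solutions
$$Z=A\Big(w+\frac{b\,w^{1-m}}{m-1}\Big),\qquad b=b_0A^{m-2},\qquad A(1-b^2)\dot A=1,\quad A(0)=1. \tag{1.4}$$
They are analytic until the time $t_c$ at which $b=1$. For $m=2$ they are self-similar ellipses, and $t_c=\infty$.

**Theorem 3 (examples).**

1. *Every solution (1.4) satisfies (H), with $t_d<t_c$.*
2. *Ellipses of axis ratio $\rho>1$ satisfy (1.1) if $\rho^2<2$, and (1.2) if $\rho^4<3/2$.*
3. *Fix $m$ and $0<\vartheta<(3/4)^{1/m}$. If $b_0$ is small, Theorem 2 applies on $[0,\vartheta t_d]$, and (1.2) holds on $[0,T]$ for some $T>t_d$.*

By part 3 with $m$ large, the threshold $t_d$ in Theorem 1 cannot be replaced by any fixed fraction of $t_d$. We do not prove convergence on all of $[0,t_d)$, and we do not describe the interface after the impact.

### Method

Liu and Ambrose [9] treat the zero bending limit of hydroelastic waves by isolating the leading operator in the tangent-angle variables of [6]. They then estimate differences of solutions in an energy whose top-order part is weighted by the vanishing parameter, adding corrections that cancel the uncontrolled terms.

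Like them, we use weighted estimates uniform in the vanishing parameter, here for an ill-posed limit. For Theorem 2 we make them on a contour inside the fluid. For Theorem 1 our weighted energy is indefinite, so we correct it by a virial identity and estimate it from both ends of the time interval. This shows that convergence forces the first-order term in $\tau$ to be holomorphic at $z_0$. That term has a branch point there.

We also draw on Richardson's moments [11], the Schwarz function formulation [7], relative perimeter functionals as in [4], and Levine's concavity argument [8].

We use the *two-constants theorem* in the following form. Suppose holomorphic functions on a domain are locally uniformly bounded, and are $O(\tau^a)$ on a fixed disc. Then on each compact subset they are $O(\tau^{\omega a})$, where $\omega>0$ depends only on the three sets.

## 2. The Cauchy transform

For $z$ inside $\Gamma$, put
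$$C_\Gamma[g](z)=\frac1{2\pi i}\oint_\Gamma\frac{g(\zeta)\,d\zeta}{\zeta-z},\qquad f_\Gamma=C_\Gamma[\bar\zeta],\qquad G_\Gamma=2i\,\partial_z^2C_\Gamma[\mathbf t].$$
Write $C^-_\Gamma$ for the same integral with $z$ outside $\Gamma$.

**Lemma 4.** *Let $\Gamma(t)$ be any smooth family of curves, with potentials $\phi$, and set $\varrho=V-\partial_n\phi$. The enclosed area grows at the rate $2\pi+\oint\varrho\,ds$, and*
$$\partial_tf_\Gamma-\tau G_\Gamma=\frac1\pi\oint_\Gamma\frac{\varrho\,ds}{\zeta-z}. \tag{2.1}$$
*The family solves (HS$_\tau$) if and only if its area grows at the rate $2\pi$ and $\partial_tf_\Gamma=\tau G_\Gamma$.*

*Proof.* The area formula follows from $\oint\partial_n\phi\,ds=2\pi$. For $h(\zeta)=(\zeta-z)^{-1}$ we have $\frac d{dt}\oint\bar\zeta h\,d\zeta=2i\oint Vh\,ds$. Green's formula and $\mathbf t_s=-\kappa n$ give
$$\oint h\,\partial_n\phi\,ds=\tau\oint\kappa nh'\,ds=\tau\oint\mathbf t\,h''\,d\zeta .$$
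This proves (2.1).

If both stated conditions hold, then $\varrho\,ds$ annihilates the constants and all such $h$. By Mergelyan's theorem it annihilates the bounded exterior holomorphic function whose real part on $\Gamma$ is $\varrho$. Hence $\varrho=0$. ∎

In particular $f_*:=f_{\Gamma_t}$ does not depend on $t$, and is holomorphic in $D_T$. Put $G_*(t)=G_{\Gamma_t}$. For an analytic curve with Schwarz function $S_\Gamma$, Plemelj's formula gives the continuations across $\Gamma$:
$$S_\Gamma=f_\Gamma-C_\Gamma^-[\bar\zeta],\qquad G_\Gamma=2i\,\partial_z^2\Big((S_\Gamma')^{-1/2}+C^-_\Gamma[\mathbf t]\Big). \tag{2.2}$$
The square root is single valued on any annular region adjoining $\Gamma$ in which $S_\Gamma'\ne0$, because it is single valued on $\Gamma$.

We next need the classical local solvability of the inverse potential problem. For $\lambda>1$, give Laurent series the algebra norm $\sum|c_k|\lambda^{|k|}$. Let $\mathcal A_\lambda$ be the real subspace of series $\sum_{k\le1}c_kw^k$ with $c_1\in\mathbb R$.

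**Lemma 5.** *Let $\Gamma$ be an analytic Jordan curve with exterior map $Z$, enclosing area $a_0$. Suppose $f_\Gamma\in H^\infty(O)$ for a neighbourhood $O$ of its closed interior. Fix $\lambda>1$ close to $1$. For $(f,a)$ near $(f_\Gamma,a_0)$ in $H^\infty(O)\times\mathbb R$, there is a unique map near $Z$ in $\mathcal A_\lambda$ whose curve has Cauchy transform $f$ and encloses area $a$. It depends real analytically on $(f,a)$.*

*Proof.* Let $P_+$ be the projection onto nonnegative Fourier modes on $|w|=1$. The conditions on the unknown map $\tilde Z$ are
$$P_+\big(\overline{\tilde Z}-f\circ\tilde Z\big)=0,\qquad \operatorname{area}(\tilde Z)=a.$$
They are analytic in $(f,\tilde Z)$, by the holomorphic functional calculus.

The linearization in a direction $\zeta$ differs from the isomorphism $\zeta\mapsto(P_+\bar\zeta,c_1(\zeta))$ by a finite-rank operator and by $\zeta\mapsto-P_+(f_\Gamma'(Z)\zeta)$. The latter is compact, as one sees by approximating $f_\Gamma'(Z)$ by Laurent polynomials. So the linearization is Fredholm of index zero.

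An element $\zeta$ of its kernel preserves the area and the Cauchy transform to first order. As in Lemma 4, its normal component vanishes, that is, $\operatorname{Re}(\zeta/wZ')=0$. Hence $\zeta=icwZ'$ with $c$ real, and $c_1(\zeta)\in\mathbb R$ forces $c=0$. The implicit function theorem applies. ∎

We apply this along $\Gamma_t$, covering a compact time interval by finitely many neighbourhoods. For each small $\delta>0$ and each $f$ near $f_*$ in $H^\infty(D_{t+\delta})$, we obtain a curve $\Gamma[f,t]$ with Cauchy transform $f$ and area $|D_t|$. Its conformal map is Lipschitz in $f$, uniformly in $t$. By local uniqueness, the curve is independent of these choices once $f$ is close enough to $f_*$.

**Lemma 6.** *Let $t<t'<t''<T$, and suppose $S_z(\cdot,t)\neq0$ on $\overline{D_{t''}}\setminus D_t$. For $f$ near $f_*$ in $H^\infty(D_{t''})$, the function $G_{\Gamma[f,t]}$ continues to $D_{t'}$, and*
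$$\|G_{\Gamma[f,t]}-G_*(t)\|_{H^\infty(D_{t'})}\le C\|f-f_*\|_{H^\infty(D_{t''})}.$$
*The constants are locally uniform in $(t,t',t'')$.*

*Proof.* The two Schwarz functions differ by $O(\|f-f_*\|)$ on a neighbourhood of $\overline{D_{t'}}\setminus D_t$. Near $\Gamma_t$ this follows from Lemma 5, and away from $\Gamma_t$ from the first formula in (2.2). So the perturbed Schwarz function has no critical point there. The second formula in (2.2) gives the continuation, and the bound on $\Gamma_{t'}$. Apply the maximum principle. ∎

## 3. Proof of Theorem 2

By (2.2), $f_*$ is holomorphic near $\overline O$. Let $H^s_+$ be the space of holomorphic functions on $O$ with boundary values in $H^s(\gamma)$. Define its norm $\|\cdot\|_s$ by Fourier series, after pulling back by a Riemann map $\psi$ of the unit disc onto $O$. In these coordinates $C_\gamma-P_+$ is smoothing.

We solve
$$v_t=\tau G_{\Gamma[f_*+v,t]},\qquad v(0)=0. \tag{3.1}$$
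Let $v$ be small in $H^2_+\subset C^1(\overline O)$, and let $\Gamma=\Gamma[f_*+v,t]$. Then $S_\Gamma'$ has no zero between $\Gamma$ and $\gamma$, and (2.2) gives
$$G_\Gamma=2i\,C_\gamma\Big[\partial_z^2\big(f_*'+v'-\partial_zC_\Gamma^-[\bar\zeta]\big)^{-1/2}\Big].$$
The curve $\Gamma$ stays away from $\gamma$. So $C^-_\Gamma[\bar\zeta]$ depends analytically on $v\in H_+^2$, with values in $C^k(\gamma)$ for every $k$.

Taylor expansion gives $G_\Gamma=G_*(t)+L_tv+Q_t(v)$, with $L_t$ real linear. By Moser's inequalities in $H^{5/2}$,
$$\|Q_t(v_1)-Q_t(v_2)\|_{1/2}\le C\sum_{i=1,2}\big(\|v_i\|_2\|v_1-v_2\|_{7/2}+\|v_i\|_{7/2}\|v_1-v_2\|_2\big). \tag{3.2}$$
The leading part of $L_tv$ is $-iC_\gamma[S_z^{-3/2}v''']$. On the unit circle, with angle $x$, this means that up to terms of order at most two,
$$L_t=-P_+\,\mathfrak a\,|\partial_x|^3,\qquad \mathfrak a=\big(S_z^{-1/2}/\mathbf t_\gamma\big)^3|\psi'|^{-3}.$$
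By (1.3) and Gårding's inequality, $\operatorname{Re}\langle L_tv,v\rangle_2\le-c\|v\|_{7/2}^2+C\|v\|_2^2$.

Introduce the weighted norm
$$|\!|\!|v|\!|\!|^2=\sup_{[0,T]}\|v\|_2^2+\tau\int_0^T\|v\|_{7/2}^2\,dt.$$
By Lions' existence theorem and Gronwall's inequality, the problem $v_t=\tau(L_tv+G_*+R)$, $v(0)=0$, has a unique solution in $C_tH^2_+\cap L^2_tH_+^{7/2}$. It satisfies
$$|\!|\!|v|\!|\!|\le C\tau+C\tau^{1/2}\|R\|_{L^2_tH^{1/2}},$$
with $C$ independent of $\tau\le1$. By (3.2), setting $R=Q_t(v)$ defines a contraction on the ball of radius $2C\tau$ for small $\tau$. This solves (3.1) with $v=O(\tau)$.

The equation shows that $v$ is $C^1$ in time on compact subsets of $O$. By Lemmas 4 and 5, $\Gamma[f_*+v,t]$ is the required solution.

Finally, let $\Gamma_0$ be any analytic Jordan curve. Lemma 5, with $f=f_{\Gamma_0}$ and $a=|D_0|+2\pi t$, gives an analytic solution of (HS$_0$) for a short time. Take $\gamma=\Gamma_\delta$ and $T=\delta/2$. Then $S_z^{-1/2}/\mathbf t_\gamma=1+O(\delta)$, so the hypotheses hold for small $\delta$. ∎

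## 4. A relative energy estimate, uniform in $\tau$

In Sections 4 and 5 we suppose, for contradiction, that a sequence as in Theorem 1 exists. We drop the index $j$, call the solutions $\Gamma(t)$, and put $f(t)=f_{\Gamma(t)}$. All statements are for large $j$. The notation $O(\tau^{a-})$ means $O(\tau^{a'})$ for every $a'<a$.

Let $a\ge1$ and $T_1<T$. A *reference of order $a$ on $[0,T_1]$* is a sequence of functions $\tilde f(z,t)$ with the following two properties.

**(R1)** For some fixed $\delta>0$, the functions $\tilde f$ and $\partial_t\tilde f$ are continuous on $\{(z,t):z\in D_{t+\delta}\}$ and holomorphic in $z$. They tend uniformly to $f_*$ and $0$ respectively.

**(R2)** With $\tilde\Gamma(t)=\Gamma[\tilde f(t),t]$, both $f-\tilde f$ and $\partial_t\tilde f-\tau G_{\tilde\Gamma}$ are $O(\tau^{a-})$ on compact subsets of $\{(z,t):0\le t\le T_1,\ z\in D_t\}$.

By Lemma 5, the conformal maps satisfy $\tilde Z\to Z$ and $\tilde Z_t\to Z_t$ in some $\mathcal A_\lambda$. Hence $\Gamma(t)$ is a normal graph over $\tilde\Gamma(t)$. Its height $\eta$ converges in the same sense as $h_j$. In every case $\|\eta\|_\infty\to0$ and $\eta_s$ is bounded, where $s$ is arclength on $\tilde\Gamma$. With $\|\cdot\|$ the $L^2$ norm, put
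$$\mathcal E=\|\eta\|^2+\tau\|\eta_s\|^2.$$

**Proposition 7.** *For a reference of order $a$ on $[0,T_1]$ and any $T_2<T_1$,*
$$\int_0^{T_2}\mathcal E\,dt=O(\tau^{2a-}).$$

*Proof.* Fix $0<a'<a$. Put $\varepsilon=\tau^{a'}$ and $K_\tau=M\log(1/\tau)$, where $M$ is a large constant chosen below. The constants $c,C$ do not depend on $M$ once $j$ is large.

**Step 1: moments and residual.** Let $\tilde w=\tilde Z^{-1}$. Let $\chi$ and $\tilde\chi$ be the indicator functions of the two bubbles.

The potential $\tilde\phi$ of $\tilde\Gamma$ is $\log|\tilde w|$ plus $\tau$ times the bounded harmonic extension of $\tilde\kappa$. It therefore continues harmonically to a fixed neighbourhood of $\Gamma_t$. There $\tilde\phi$ and $\tilde\phi_t$ converge, with all spatial derivatives, to their counterparts for (HS$_0$). On $\tilde\Gamma$ put $U=\partial_n\tilde\phi$ and $\varrho=\tilde V-U$.

Let $\gamma_r=Z(\{|w|=r\},t)$, with $r<1$ close to $1$. For $k\ge1$, the formulas of Green and Cauchy, together with (2.1), give
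$$2i\int(\chi-\tilde\chi)\tilde w^{-k}=\oint_{\gamma_r}(f-\tilde f)\tilde w^{-k}dz,\qquad 2i\oint_{\tilde\Gamma}\varrho\,\tilde w^{-k}ds=\oint_{\gamma_r}(\partial_t\tilde f-\tau G_{\tilde\Gamma})\tilde w^{-k}dz.$$
For $k=0$ both left sides vanish, since both areas equal $|D_t|$.

The right sides are $O(\tau^{a-})r^{-2k}$, and $r$ is arbitrarily close to $1$. So they are $O(\tau^{a-})$ uniformly for $k\le K_\tau$. Moreover $\varrho|\tilde Z_w|$ continues from $|w|=1$ to a bounded holomorphic function on a fixed annulus. For large $M$, its Fourier modes beyond $K_\tau$ therefore sum to $O(\tau^a)$ in $C^2$. We conclude that
$$\Big|\int(\chi-\tilde\chi)\tilde w^{-k}\Big|\le\frac{\varepsilon}{K_\tau}\quad(0\le k\le K_\tau),\qquad \|\varrho\|_{C^2}\le\varepsilon. \tag{4.1}$$

**Step 2: the energy identity.** Let $q=\phi-\tilde\phi$, which is bounded and harmonic outside $\Gamma$. Define
$$F=\int(\chi-\tilde\chi)\tilde\phi-\tau\big(|\Gamma|-|\tilde\Gamma|\big),\qquad \mathcal D=\int(1-\chi)|\nabla q|^2,\qquad N=\mathcal D+\mathcal E.$$
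Since $\tilde\phi=\tau\tilde\kappa$ on $\tilde\Gamma$, we have $F'=-\int_\Gamma Vq+\int(\chi-\tilde\chi)\tilde\phi_t$. Insert $V=\partial_nq+\partial_n\tilde\phi$. Use Green's formula, and the identity $\oint\kappa\,\partial_n\tilde\phi=\oint\nabla^2\tilde\phi(\mathbf t,\mathbf t)$ on both curves. This gives
$$F'=\mathcal D+\int(\chi-\tilde\chi)\big(\tilde\phi_t+|\nabla\tilde\phi|^2\big)-\tau\Big(\int_\Gamma-\int_{\tilde\Gamma}\Big)\nabla^2\tilde\phi(\mathbf t,\mathbf t). \tag{4.2}$$

Let $\xi$ be the gradient of the signed distance to $\tilde\Gamma$, pointing outward, and let $\xi^\perp=i\xi$. On $\Gamma$ write $\mathbf t=\cos\theta\,\xi^\perp+\sin\theta\,\xi$. Then $\tan\theta=\eta_s/J$, where $J=1+\tilde\kappa\eta$. Introduce the measures
$$dE=\tfrac12U\eta^2\,ds,\qquad dX=\tau(1-\cos\theta)\,ds_\Gamma .$$
The slopes are bounded, so $\int dE+\int dX$ is comparable to $\mathcal E$. We have $|\Gamma|-|\tilde\Gamma|=\int_\Gamma(1-\cos\theta)+\int(\chi-\tilde\chi)\operatorname{div}\xi$, and $\tilde\phi-\tau\operatorname{div}\xi$ vanishes on $\tilde\Gamma$. Hence
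$$F=\int dE-\int dX+O\big((\|\eta\|_\infty+\tau)\mathcal E\big). \tag{4.3}$$

Put $\alpha=\nabla^2\tilde\phi(\xi^\perp,\xi^\perp)$, $\beta=\nabla^2\tilde\phi(\xi^\perp,\xi)$ and $Y=\alpha\xi-2\beta\xi^\perp$. The Hessian is trace free, so on $\Gamma$
$$\nabla^2\tilde\phi(\mathbf t,\mathbf t)=\alpha\cos2\theta+\beta\sin2\theta=Y\cdot n-(1-\cos\theta)\big[\alpha(1+2\cos\theta)+2\beta\sin\theta\big].$$
With $\Pi=\tilde\phi_t+|\nabla\tilde\phi|^2-\tau\operatorname{div}Y$, identity (4.2) becomes
$$F'=\mathcal D+\int(\chi-\tilde\chi)\Pi+\int\big[\alpha(1+2\cos\theta)+2\beta\sin\theta\big]dX .$$

We evaluate $\Pi$ on $\tilde\Gamma$. There $\partial_s\tilde\phi=\tau\tilde\kappa_s$, so $\alpha=\tilde\kappa U+\tau\tilde\kappa_{ss}$ and $\beta=U_s-\tau\tilde\kappa\tilde\kappa_s$. Since $Y=-(\nabla^2\tilde\phi)\xi-\beta\xi^\perp$ and $\operatorname{div}\xi^\perp=0$,
$$\operatorname{div}Y=-\tilde\kappa\alpha-\beta_s=-U_{ss}-\tilde\kappa^2U+\tau\tilde\kappa_s^2.$$
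Differentiating $\tilde\phi=\tau\tilde\kappa$ along the normal motion gives $\tilde\phi_t+\tilde VU=-\tau(\tilde V_{ss}+\tilde\kappa^2\tilde V)$. Therefore
$$\Pi=-(U+\tau\partial_s^2+\tau\tilde\kappa^2)\varrho=O(\varepsilon)\quad\text{on }\tilde\Gamma.$$

Identify $\tilde\Gamma$ with $\Gamma_t$ through the conformal angle $x$. Then
$$U\to V_0,\qquad \alpha\to\kappa_0V_0,\qquad \beta\to\partial_sV_0,\qquad \partial_\xi\Pi\to\dot V_0-\kappa_0V_0^2.$$
For the last limit, the potential $\phi_0$ of (HS$_0$) satisfies $\partial_n^2\phi_0=-\kappa_0V_0$ and $\dot V_0=\partial_n\partial_t\phi_0+V_0\partial_n^2\phi_0$. Taylor expansion of $\Pi$ in the normal direction now yields
$$
F'=\mathcal D+\int\Big(\frac{\dot V_0}{V_0}-\kappa_0V_0\Big)dE+\int\big[\kappa_0V_0(1+2\cos\theta)+2\,\partial_sV_0\sin\theta\big]dX+o(\mathcal E)+O(\varepsilon\mathcal E^{1/2}). \tag{4.4}
$$

**Step 3: the virial correction.** Let $K=K(t)=\min(K_\tau,\|\eta\|_\infty^{-1/3})$. Then $K\to\infty$ uniformly in $t$, and $\|\eta\|_\infty+\tau^{1/2}\le2K^{-3}$. We claim that for any function $\nu$ bounded in $C^1(\tilde\Gamma)$,
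$$\Big|\int2\nu\,dE-\int\nu(1+\cos\theta)\,dX\Big|\le C\big(N/K+\varepsilon^2\big). \tag{4.5}$$

The curvature of a normal graph satisfies $\kappa J=\tilde\kappa\cos\theta-\partial_s\sin\theta$. So the boundary value $q=\tau\kappa-\tilde\phi$ satisfies
$$Jq=-U\eta-\tau\,\partial_s\sin\theta+R,\qquad |R|\le C(\eta^2+\tau|\eta|+\tau\eta_s^2). \tag{4.6}$$
In particular $\|R\|\le CK^{-3}\mathcal E^{1/2}$.

Set $g=ds/dx$, $u=g\eta$ and $p=gJq/U$. Let $P_L$ be the projection onto the modes $e^{ikx}$ with $|k|\le L$. By (4.6),
$$\|P_{K^2}(p+u)\|\le C\tau K^2\|\eta_s\|+C\|R\|\le CK^{-1}\mathcal E^{1/2}. \tag{4.7}$$
For $0\le k\le K$ we have $k\|\eta\|_\infty\le1$, so
$$\int(\chi-\tilde\chi)\tilde w^{-k}=\int ue^{-ikx}dx+O(K\|\eta\|^2).$$
Since $u$ is real, (4.1) gives $\|P_Ku\|\le C(\varepsilon+K^{-1}\mathcal E^{1/2})$. By (4.7), $\|P_Kp\|$ obeys the same bound.

The curves are uniformly Lipschitz, and so is the factor $gJ/U$. The trace theorem therefore gives $\|p\|_{H^{1/2}}^2\le C(\mathcal D+\|p\|^2)$. Insert this in $\|p\|^2\le\|P_Kp\|^2+K^{-1}\|p\|^2_{H^{1/2}}$, absorb the term $CK^{-1}\|p\|^2$, and use (4.7) again. We obtain
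$$\|p\|^2+\|P_{K^2}u\|^2\le C(N/K+\varepsilon^2).$$
Splitting $u$ at frequency $K^2$, we find
$$\Big|\int\nu Jq\,\eta\,ds\Big|=\Big|\int\frac{\nu U}{g}\,pu\,dx\Big|\le C\|p\|\,\|P_{K^2}u\|+\frac CK\|p\|_{H^{1/2}}\|u\|\le C(N/K+\varepsilon^2).$$
Now multiply (4.6) by $\nu\eta$ and integrate by parts. We have $\tau\eta_s\sin\theta\,ds=(1+\cos\theta)\,dX$, and the terms containing $R$ or $\nu_s$ are $O(\mathcal E/K)$. This proves (4.5).

Taking $\nu=1$, and using (4.3) and $1+\cos\theta\le2$, we also obtain
$$F\le C(N/K+\varepsilon^2). \tag{4.8}$$

**Step 4: coercivity.** We claim that there is a continuous function $\mu(t)$, independent of $j$, such that
$$F'\ge\mu F+cN-C\varepsilon^2,\qquad F(0)\ge-C\varepsilon^2. \tag{4.9}$$
In each case the last term of (4.4) is absorbed by Young's inequality.

*Case (a).* Here $\eta$ is bounded in every $C^k$. Splitting at frequency $\tau^{-1/4}$ gives $\tau\|\eta_s\|^2\le C\tau^{1/2}\|\eta\|^2+\varepsilon^2$. So $F\ge c\mathcal E-C\varepsilon^2$ by (4.3). Also $F'\ge\mathcal D-C\mathcal E-C\varepsilon^2$ by (4.4). Take $\mu$ to be a large negative constant.

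At $t=0$ the height $\eta$ is bounded in every $C^k$ in all three cases, because $\Gamma(0)=\Gamma_0$. The same argument therefore gives the bound on $F(0)$.

*Case (b).* Add to (4.4) the expression in (4.5), with $\nu=\frac32\kappa_0V_0-c_0$. Since $\theta\to0$ uniformly, the coefficients of $dE$ and $dX$ become
$$\dot V_0/V_0+2\kappa_0V_0-2c_0\qquad\text{and}\qquad 2c_0+o(1).$$
By (1.1), both are positive for small $c_0>0$. Take $\mu=0$.

*Case (c).* Add the expression in (4.5) with $\nu=2\kappa_0V_0$, and subtract $\mu F$ using (4.3). The coefficients become
$$\dot V_0/V_0+3\kappa_0V_0-\mu\qquad\text{and}\qquad\mu-\kappa_0V_0+2\,\partial_sV_0\sin\theta.$$
Both are positive if $\mu(t)$ is the mean of the two sides of (1.2).

**Step 5: the final time.** The slope bound gives $\|\eta\|_\infty^3\le C\|\eta\|^2$. So (4.8) implies
$$F\le C\big(N/K_\tau+N^{10/9}+\varepsilon^2\big).$$
Choose $C_1$ large. Whenever $F\ge C_1\varepsilon^2$, (4.8) gives $F+\varepsilon^2\le CN/K=o(N)$. Then (4.9) gives
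$$F'\ge cN\ge c\min\big(K_\tau F,\ F^{9/10}\big).$$
If $F(T_2)\ge C_1\varepsilon^2$, this inequality persists on $[T_2,T_1]$. Since $F=o(1)$ by (4.3), it would follow that
$$T_1-T_2\le C\int_{C_1\varepsilon^2}^{F(T_1)}\Big(\frac1{K_\tau y}+y^{-9/10}\Big)dy\le\frac{Ca}{M}+o(1).$$
This is false for large $M$. Hence $F(T_2)\le C_1\varepsilon^2$.

Multiply (4.9) by $\exp(-\int_0^t\mu)$ and integrate over $[0,T_2]$. This gives $\int_0^{T_2}N\,dt\le C\varepsilon^2$. ∎

## 5. Proof of Theorem 1

### References of every order

Fix times $T>T_0>T_1>T_2>\dots>T_\infty>t_d$. Since $|S_z|=1$ on $\Gamma_t$, there is $\delta_0\in(0,T-T_0)$ such that $S_z(\cdot,t)\ne0$ on $D_{t+\delta_0}\setminus D_t$ for $t\le T_0$. Put
$$\sigma(t)=\max(t_d,\,t+\delta_0),\qquad W_n=\{(z,t):\ 0\le t<T_n,\ z\in D_{\sigma(t)}\cap D_{T_n}\}.$$
By (H), $S_z(\cdot,t)\neq0$ on $D_{\sigma(t)}\setminus D_t$. Define inductively
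$$f_0(t)=f(T_0),\qquad G_n(t)=G_{\Gamma[f_n(t),t]},\qquad f_{n+1}(t)=f(T_{n+1})-\tau\int_t^{T_{n+1}}G_n(s)\,ds.$$

**Lemma 8.** *For each fixed $n$, we have $f_n\to f_*$, $\partial_tf_n\to0$ and $G_n\to G_*$ uniformly on compact subsets of $W_n$. Moreover, $f_n$ is a reference of order $a=1+n/2$ on every compact interval $[0,T']\subset[0,T_n)$.*

*Proof.* Uniform convergence of the curves gives $f(T_n)\to f_*$ locally uniformly in $D_{T_n}$. If $(z,t)\in W_{n+1}$ and $t\le s\le T_{n+1}$, then $(z,s)\in W_n$, because $\sigma$ is nondecreasing. The first assertion now follows by induction from Lemma 6. It implies (R1).

For $n=0$, (R2) follows from Lemma 4, since the lengths of the curves are bounded.

Assume (R2) for $n$, and let $(z,t)$ range over a compact subset of $\{t\le T_{n+1},\ z\in D_t\}$. For $s\ge t$, the point $z$ stays a fixed distance from $\Gamma_s$. So $|G_{\Gamma(s)}(z)-G_n(z,s)|\le C\|\eta(s)\|_{H^1}$. Proposition 7 gives
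$$\tau\int_t^{T_{n+1}}\big|G_{\Gamma(s)}(z)-G_n(z,s)\big|\,ds=O\big(\tau^{(a+1/2)-}\big). \tag{5.1}$$
By Lemma 4, the left side bounds $|f-f_{n+1}|$. This is the first half of (R2) for $n+1$.

It follows that $f_{n+1}-f_n=O(\tau^{a-})$ on each curve $Z(\{|w|=r\},t)$ with $r<1$ close to $1$. For $t\le T'<T_{n+1}$, this difference is also bounded on $D_{t+\delta}$ for a fixed $\delta$. Apply the three-circle theorem in $w$, taking $r$ close to $1$. For every $a'<a$ we find $\delta'>0$ such that $f_{n+1}-f_n=O(\tau^{a'})$ on $D_{t+\delta'}$.

By Lemma 5, the two conformal maps then differ by $O(\tau^{a'})$. Hence, on compact subsets of $\{z\in D_t\}$,
$$\partial_tf_{n+1}-\tau G_{n+1}=\tau(G_n-G_{n+1})=O(\tau^{(a+1)-}).$$
This completes (R2). ∎

### The first-order term

Fix $t_d<T'<T''<T_\infty$, and put
$$H(z)=\int_0^{T'}G_*(z,s)\,ds,\qquad z\in D_{t_d}.$$

**Lemma 9.** *There is $\omega>0$ such that, on every compact set $Q\subset D_{t_d}$,*
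$$\frac{f(T')-f_*}{\tau}=H+O(\tau^{\omega}).$$
*The exponent $\omega$ does not depend on $Q$.*

*Proof.* The function $f(T_n)-f_*$ is bounded on $D_{T_\infty}$. By Lemma 4 it is $O(\tau)$ on a fixed closed disc in $D_0$. The two-constants theorem makes it $O(\tau^\omega)$ on $D_{T''}$, with $\omega\in(0,1)$ independent of $n$.

Also $f_n-f(T_n)=O(\tau)$ locally uniformly in $W_n$. Lemma 6 therefore gives, for every $n$,
$$G_n-G_*=O(\tau^\omega)\quad\text{on }Q\times[0,T']. \tag{5.2}$$

Now consider
$$\Psi_n=f(T')-f_*-\tau\int_0^{T'}G_n\,ds.$$
It is holomorphic and locally uniformly bounded in $D_{t_d}$. Since $f(0)=f_*$, (5.1) shows that $\Psi_n=O(\tau^{1+n/2})$ on the fixed disc in $D_0$. Choose $n$ large, depending on $Q$. The two-constants theorem then gives $\Psi_n=O(\tau^2)$ on $Q$. Combine this with (5.2). ∎

Choose a disc $\Delta=\{|z-z_1|<r\}\subset D_{t_d}$ whose closure meets $\Gamma_{t_d}$ only at $z_0$.

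**Lemma 10.** *In $\Delta$, near $z_0$, we have $H=H_1+(z-z_0)^{-3/2}H_2$. Here $H_1$ and $H_2$ are holomorphic at $z_0$, and $H_2(z_0)\ne0$.*

*Proof.* Fix a small $s_1>0$. By (H), (2.2) and compactness, $G_*(\cdot,s)$ is holomorphic and bounded in a fixed neighbourhood of $z_0$ for $s_1\le s\le T'$. So, modulo functions holomorphic at $z_0$,
$$H=2i\,\partial_z^2\int_0^{s_1}S_z(z,s)^{-1/2}\,ds.$$
Since $S_{zt}(z_0,0)\ne0$, we can use $y=S_z(z,s)$ as a local holomorphic coordinate in place of $s$. Integrate $y^{-1/2}\,\partial s/\partial y$ term by term in $y$. This gives a holomorphic function $\Lambda$ near $(z_0,0)$ with
$$S_z^{-1/2}=\partial_s\big(\Lambda S_z^{1/2}\big),\qquad \Lambda(z_0,0)=2/S_{zt}(z_0,0)\neq0.$$
The endpoint $s=s_1$ contributes a holomorphic function. The endpoint $s=0$ contributes $(z-z_0)^{1/2}$ times a nonvanishing holomorphic function, because the zero of $S_z(\cdot,0)$ is simple. Differentiate twice. ∎

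### The contradiction

Let $c_k$ be the Taylor coefficients of $H$ at $z_1$. The only singularity of $H$ on $\partial\Delta$ is $z_0$. By Lemma 10 and Darboux's theorem, $|c_k|r^k\ge c\,k^{1/2}$ for all large $k$.

On the other hand, $T'>t_d$. So $f(T')-f_*$ is holomorphic and bounded on a fixed disc $|z-z_1|\le r_+$ with $r_+>r$. Apply Cauchy's estimate on this disc, and apply Lemma 9 on the circle $|z-z_1|=r_-$, for any $r_-<r$. This gives
$$c\,k^{1/2}\le C\tau^{-1}(r/r_+)^k+C(r_-)\,\tau^{\omega}(r/r_-)^k .$$

Take $k=\lceil2\log(1/\tau)/\log(r_+/r)\rceil$. Since $\omega$ does not depend on $r_-$, we may fix $r_-$ so that $\log(r/r_-)\le\frac\omega4\log(r_+/r)$. The right side is then $O(\tau+\tau^{\omega/2})$, while the left side tends to infinity. This contradiction proves Theorem 1. ∎

## 6. Proof of Theorem 3

**Part 1.** For (1.4) we have $S(Z(w))=A\big(w^{-1}+bw^{m-1}/(m-1)\big)$. Hence
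$$f_*=\frac{b_0z^{m-1}}{m-1},\qquad S_z=-\frac{1-bw^m}{w^2(1-bw^{-m})}. \tag{6.1}$$
The area $\pi A^2(1-b^2/(m-1))$ grows at the rate $2\pi$. So (1.4) solves (HS$_0$), by Lemma 4.

The zeros of $S_z$ in the fluid are simple. They are the $m$-th roots of unity multiplied by
$$\mathcal R(t)=Ab^{-1/m}\Big(1+\frac{b^2}{m-1}\Big).$$
Since $Ab^{-1/m}=b_0^{-1/m}A^{2/m}$, we have $\dot{\mathcal R}>0$.

The largest modulus on $\Gamma_t$ is that of the tip $Z(1,t)=A(1+b/(m-1))$, which increases in time. Initially the tip lies below $\mathcal R(0)$. As $t\to t_c$ it tends to $\mathcal R(t_c)>\mathcal R(0)$ if $m\ge3$, and to infinity if $m=2$.

Define $t_d<t_c$ by $Z(1,t_d)=\mathcal R(0)=:z_0$. Then $D_{t_d}\subset\{|z|<\mathcal R(0)\}$, and $S_{zt}=-\dot{\mathcal R}S_{zz}\neq0$ at $(z_0,0)$. So (H) holds. For example, the three-fold bubble with $b_0=1.2^{-3}$ has $t_d\approx0.0463$ and $t_c\approx0.33$.

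**Part 2.** The ellipses are dilates of one another. Conditions (1.1) and (1.2) do not depend on the unit of time, so normalize $\dot A/A=1$ at the instant considered. Then $V_0=z\cdot n$ and $\partial_sV_0=\kappa_0\,z\cdot\mathbf t$. The speed scales like $1/A$ along the dilation, so $\dot V_0=-V_0-(z\cdot\mathbf t)\,\partial_sV_0$.

Let $y\in[1/\rho,\rho]$ be $(z\cdot n)^2$ divided by the product of the semi-axes. On an ellipse,
$$\kappa_0V_0=y^2,\qquad \kappa_0(z\cdot\mathbf t)^2/V_0=(\rho-y)(y-1/\rho).$$
Thus
$$\dot V_0/V_0=y^2-(\rho+1/\rho)y,\qquad |\partial_sV_0|=y\sqrt{(\rho-y)(y-1/\rho)}\le\tfrac12(\rho^2-1).$$
Condition (1.1) reads $3y>\rho+1/\rho$. It holds everywhere when $\rho^2<2$. In that range, the left side of (1.2) equals $3\rho^{-2}-1$ and the right side is at most $2\rho^2-1$. So $\rho^4<3/2$ suffices for (1.2).

**Part 3.** Let $b_0\to0$. Then $\mathcal R(0)\sim b_0^{-1/m}$. Since $A(t_d)\le\mathcal R(0)$, we get $b=O(b_0^{2/m})$ on $[0,t_d]$, and $t_d\sim\mathcal R(0)^2/2$.

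After multiplication by $A^2$, the two sides of (1.2) are continuous functions of $b$ alone. At $b=0$ they equal $2$ and $1$. So (1.2) holds up to a time beyond $t_d$.

Choose $r$ with $\vartheta<r^2<(3/4)^{1/m}$, and let $\gamma$ be the circle $|z|=r\mathcal R(0)$. For small $b_0$ it encloses $\overline{D_{\vartheta t_d}}$, and it encloses no zero of $S_z$ in the fluid. On $\gamma$, for $t\le\vartheta t_d$, we have $z=Aw(1+o(1))$ and
$$|bw^m|=r^mA^{-2}(1+o(1))\le r^m+o(1).$$
By (6.1), $S_z^{-1/2}=iw(1-bw^{-m})^{1/2}(1-bw^m)^{-1/2}$. Since $\mathbf t_\gamma=iz/|z|$ and $r^m<\sqrt3/2$,
$$\big|\arg(S_z^{-1/2}/\mathbf t_\gamma)\big|\le\tfrac12\arcsin(r^m)+o(1)<\pi/6 .$$
This gives (1.3). ∎

## References

1. D. M. Ambrose, *The zero surface tension limit of two-dimensional interfacial Darcy flow*, J. Math. Fluid Mech. 16 (2014).
2. H. D. Ceniceros, T. Y. Hou, *The singular perturbation of surface tension in Hele-Shaw flows*, J. Fluid Mech. 409 (2000).
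3. O. Costin, S. Tanveer, *Complex singularity analysis for a nonlinear PDE*, Comm. Partial Differential Equations 31 (2006); arXiv:math/0608305.
4. J. Fischer, S. Hensel, *Weak–strong uniqueness for the Navier–Stokes equation for two fluids with surface tension*, Arch. Ration. Mech. Anal. 236 (2020).
5. P. T. Flynn, H. Q. Nguyen, *The vanishing surface tension limit of the Muskat problem*, Comm. Math. Phys. 382 (2021); arXiv:2001.10473.
6. T. Y. Hou, J. S. Lowengrub, M. J. Shelley, *Removing the stiffness from interfacial flows with surface tension*, J. Comput. Phys. 114 (1994).
7. S. D. Howison, *Complex variable methods in Hele-Shaw moving boundary problems*, European J. Appl. Math. 3 (1992).
8. H. A. Levine, *Some nonexistence and instability theorems for solutions of formally parabolic equations of the form $Pu_t=-Au+\mathcal F(u)$*, Arch. Ration. Mech. Anal. 51 (1973).
9. S. Liu, D. M. Ambrose, *Asymptotics of two-dimensional hydroelastic waves: the zero mass, zero bending limit*, arXiv preprint (2024).
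10. E. Pauné, M. Siegel, J. Casademunt, *Effects of small surface tension in Hele-Shaw multifinger dynamics: an analytical and numerical study*, Phys. Rev. E 66 (2002), 046205.
11. S. Richardson, *Hele Shaw flows with a free boundary produced by the injection of fluid into a narrow channel*, J. Fluid Mech. 56 (1972).
12. M. Siegel, S. Tanveer, *Singular perturbation of smoothly evolving Hele-Shaw solutions*, Phys. Rev. Lett. 76 (1996), 419.
13. M. Siegel, S. Tanveer, W.-S. Dai, *Singular effects of surface tension in evolving Hele-Shaw flows*, J. Fluid Mech. 323 (1996).
14. S. Tanveer, *Evolution of Hele-Shaw interface for small surface tension*, Philos. Trans. Roy. Soc. London A 343 (1993), 155.
15. X. Xie, S. Tanveer, *Rigorous results in steady finger selection in viscous fingering*, Arch. Ration. Mech. Anal. 166 (2003).
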